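# A logarithmic law for noncommutative rational functions of random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r$ be any nonzero noncommutative rational function, evaluated at independent $N\times N$ complex Wigner and i.i.d. matrices. The entries may be discrete and have vanishing third moments. We prove a central limit theorem for $\log|\det r|$ on the scale $\sqrt{\log N}$, with no boundedness or stability assumption. The covariance is determined by factorization: distinct irreducible factors become independent, and each has variance $0$, $\frac14$, $\frac13$ or $\frac12$ times $\log N$. We also prove a central limit theorem for the eigenvalue counting function of every self-adjoint rational function at every energy. Both results are applied to the transmission eigenvalues of a quantum dot.

## 1. Introduction and results

A basic sign of the rigidity of random matrix spectra is that the log-determinant, a sum of $N$ terms, fluctuates only on the scale $\sqrt{\log N}$. For i.i.d. matrices this is Girko's logarithmic law, see [NV]. For Wigner matrices it is proved in [TV] at the centre of the spectrum and in [JKOP] at the edge. Eigenvalue counts fluctuate on the same scale [CL, Gu].

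Models of open quantum systems are built from several random matrices by sums, products and inverses. Erdős, Krüger and Nemish [EKN] studied scattering in quantum dots from this point of view. They proved a global law for rational expressions with stably invertible denominators, and a local law under stability assumptions on the associated Dyson equation. The global law for unbounded expressions is due to Collins, Mai, Miyagawa, Parraud and Yin [CMMPY].

Determinants are harder, since they are sensitive to the smallest singular values. For polynomials, the leading term of order $N$ is the key to the recent Brown measure theorems [H1, H2, CKMYZ]. Strong Szegő theorems are available for stable polynomials [JRR]. For self-adjoint polynomials, bulk universality is known at regular energies [BU].

We determine the fluctuations around the leading term for *every* rational function. The answer resembles Selberg's central limit theorem for products of $L$-functions, with irreducible linear pencils in place of primitive $L$-functions. The irreducible pencils fall into five types, and the variance depends only on the type.

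### 1.1. Model and main theorems

We consider Hermitian $N\times N$ matrices $X=(X_1,\dots,X_d)$ with the following properties.

* **(H1)** $X$ consists of Wigner matrices and of pairs $\sqrt2\operatorname{Re}W$, $\sqrt2\operatorname{Im}W$, where $W$ has independent entries. The underlying matrices are independent.
* **(H2)** Their entries $x$ are centred, have variance $1/N$, and satisfy $\mathbb E|\sqrt Nx|^p\le C_p$ for all $p$.
* **(H3)** Except on the diagonals of the Wigner matrices, $\mathbb Ex^2=\mathbb Ex^3=\mathbb Ex^2\bar x=0$.

Let $s=(s_1,\dots,s_d)$ be a free semicircular family with trace $\tau$. A *rational function* $r$ is an element of the free skew field in self-adjoint variables $x_1,\dots,x_d$. By [MSY], $r(s)$ is a well-defined, possibly unbounded, affiliated operator.

A *pencil* of size $n$ is $L=A_0+\sum_{\alpha\ge1} A_\alpha x_\alpha$ with $A_\alpha\in\mathbb C^{n\times n}$. It is *full* if it is invertible over the free field. Two pencils $L$ and $PLQ$, with $P,Q\in GL_n(\mathbb C)$, are *equivalent*. A nonconstant pencil is an *atom* if
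$$\dim\sum_{\alpha\ge0}A_\alpha U>\dim U\qquad\text{for all subspaces }0\ne U\ne\mathbb C^n .$$
The *class* $\mathfrak a$ of an atom $L$ consists of all pencils equivalent to $L$ or to $L^*$.

Every $r\neq0$ can be written as $r=u^*L^{-1}v$, where $L$ and $\widetilde L=\begin{pmatrix}0&u^*\\v&L\end{pmatrix}$ are full (see [CMMPY]). Every full pencil is equivalent to a block triangular one whose diagonal blocks are atoms or nonzero constants. Let $n_{\mathfrak a}(r)$ be the number of blocks of class $\mathfrak a$ in $\widetilde L$, minus that number for $L$. This is Cohn's divisor of $r$ [Co], with adjoints identified.

Proposition 2.2 shows that each class has exactly one of the types below. In the last three rows the class contains a self-adjoint pencil $H$, and $\rho(\eta)=\operatorname{Im}(\operatorname{Tr}\otimes\tau)(H(s)-i\eta)^{-1}$ as $\eta\downarrow0$.

| type | definition | $v_{\mathfrak a}$ |
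|---|---|---|
| regular | $L(s)$ has a bounded inverse | $0$ |
| non-Hermitian | not regular, $L$ not equivalent to $L^*$ | $1/4$ |
| bulk | $\rho(\eta)\asymp1$ | $1/2$ |
| edge | $\rho(\eta)\asymp\eta^{1/2}$ | $1/3$ |
| cusp | $\rho(\eta)\asymp\eta^{1/3}$ | $1/2$ |

**Theorem 1.1 (Logarithmic law).** *Assume (H1)–(H3). For every rational function $r\ne0$, the matrix $r(X)$ is defined and invertible with probability tending to one. The variables*
$$\frac{\log|\det r(X)|-N\,\tau(\log|r(s)|)}{\sqrt{\log N}}$$
*converge in finite-dimensional distributions to a centred Gaussian family $\xi(r)$ with*
$$\mathbb E\,\xi(r)\xi(r')=\sum_{\mathfrak a}v_{\mathfrak a}\,n_{\mathfrak a}(r)\,n_{\mathfrak a}(r').$$

A self-adjoint rational function $h\neq0$ also has signed multiplicities $m_{\mathfrak a}(h)\in\mathbb Z$, defined in Appendix A.

**Theorem 1.2 (Counting function).** *Assume (H1)–(H3). For self-adjoint $h\ne0$, the variables*
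$$\frac{\#\{\text{negative eigenvalues of }h(X)\}-N\,\tau(\mathbf 1_{h(s)<0})}{\sqrt{\log N}}$$
*converge, jointly with those of Theorem 1.1, to a centred Gaussian family independent of $\xi$. Its covariance is $\frac1{2\pi^2}\sum_{\mathfrak a\text{ bulk}}m_{\mathfrak a}(h)m_{\mathfrak a}(h')$.*

Replacing $h$ by $h-E$ covers every energy $E$.

Consider now the quantum dot of [EKN] with a Wigner Hamiltonian $X_1$, square i.i.d. contacts $W_1,W_2$, energy $E\in\mathbb R$ and coupling $\gamma>0$. Its transmission eigenvalues $\lambda_j$ are the eigenvalues of $\mathsf T\mathsf T^*$, where
$$\mathsf T=2\gamma W_2^*q^{-1}W_1,\qquad q=E-X_1+i\gamma(W_1W_1^*+W_2W_2^*).$$
Let $F$ be their limiting distribution function.

**Corollary 1.3 (Transmission eigenvalues).** *Under (H1)–(H3),*
$$\frac{\sum_j\log\lambda_j-N\int\log\lambda\,dF}{\sqrt{\log N}}\Rightarrow\mathcal N(0,2),\qquad \frac{\#\{j:\lambda_j<\lambda\}-NF(\lambda)}{\sqrt{\log N}}\Rightarrow\mathcal N\Big(0,\frac1{2\pi^2}\Big),$$
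*the latter for every $\lambda\in(0,1)$ with $F'(\lambda)>0$.*

**Remark 1.4.** The condition $\mathbb Ex^2=0$ cannot be dropped: the commutator of two real symmetric matrices is singular for every odd $N$. The third moment conditions are a limitation of our comparison argument.

Section 2 reduces the theorems to atoms and classifies their singularities. Under a flatness assumption, the classification into edges and cusps is due to [AEK]. Section 3 treats Gaussian matrices by a matrix-valued form of the random characteristics of von Soosten and Warzel [SW]. The covariance formula arising there has a macroscopic counterpart in [BCDF]. Section 4 passes to general entries by an interpolation taken from [KY]. Section 5 controls the smallest eigenvalues by applying the hole-filling trick of elliptic regularity theory to the loop equation. Section 6 completes the proofs.

We write *w.o.p.* for probability $1-O(N^{-D})$ for every $D$, and use $O_{\mathbb P},o_{\mathbb P}$ for bounds in probability. Constants may depend on the pencils and on the $C_p$.

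## 2. The Dyson equation of an atom

### 2.1. Basic identities

Let $H$ be a self-adjoint pencil of size $m$, and let $Z\in\mathbb C^{m\times m}$ have $Y=\operatorname{Im}Z>0$. With $\langle\cdot\rangle=\mathrm{id}\otimes\frac1N\operatorname{Tr}$, put
$$G=(H(X)-Z)^{-1},\quad g=\langle G\rangle,\quad M=(\mathrm{id}\otimes\tau)(H(s)-Z)^{-1},\quad V=\operatorname{Im}M.$$
By [HRS], $M$ is the unique solution with positive imaginary part of
$$-M^{-1}=Z-A_0+\mathcal S[M],\qquad \mathcal S[R]=\sum_{\alpha\ge1}A_\alpha RA_\alpha. \tag{2.1}$$
In particular $M$ is semialgebraic in $Z$. Taking imaginary parts gives
$$V=M(Y+\mathcal S[V])M^*=M^*(Y+\mathcal S[V])M. \tag{2.2}$$
The Ward identity $\operatorname{Im}G=GYG^*=G^*YG$ and a Neumann series give
$$\|V^{-1/2}(M(Z')-M(Z))V^{-1/2}\|\le\frac{\varepsilon}{1-\varepsilon}\quad\text{if }\ \varepsilon=\|Y^{-1/2}(Z'-Z)Y^{-1/2}\|<1, \tag{2.3}$$
and the same bound for $g$, with $\operatorname{Im}g(Z)$ in place of $V$.

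We represent each class by a *basic pencil* $H$. This is a self-adjoint atom if the class contains one. Otherwise it is the Hermitization $\begin{pmatrix}0&L\\L^*&0\end{pmatrix}$, and then $L$ is not equivalent to $L^*$ by Lemma A.1. For basic pencils we take $Z=i\eta$ with $0<\eta\le1$ and write $\rho=\operatorname{Tr}V$.

**Lemma 2.1 (Isotropy).** *For a basic pencil, $V\asymp\rho$, $\mathcal S[1]\gtrsim1$ and $\|M\|+\|M^{-1}\|\lesssim1$. The limits $M_0=\lim M$ and $V_0=\lim V/\rho>0$ exist as $\eta\downarrow0$, and $\rho\asymp\eta^{\beta-1}$ for some $\beta\in[1,2]$. Moreover, w.o.p., $\operatorname{Im}g\gtrsim\operatorname{Tr}\operatorname{Im}g$ for all $\eta\in(0,1]$.*

*Proof.* Let $L$ be the atom and $e$ a unit vector. Lemma B.1 gives $L^*L+ee^*\otimes1\ge c$. Multiply by $\eta(L^*L+\eta^2)^{-1}$ and take the trace. The partial trace $I$ of this multiplier then satisfies $e^*Ie\ge c\operatorname{Tr}I-C\eta$. Since $\|L\|\lesssim1$, also $I\gtrsim\eta$, and hence $I\gtrsim\operatorname{Tr}I$. The same holds for $L^*$, with the same trace. This proves the bounds on $V$ and $\operatorname{Im}g$.

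The coefficients $A_\alpha$, $\alpha\ge1$, of an atom have no common kernel, so $\mathcal S[1]\gtrsim1$. Now (2.2) bounds $M$, and (2.1) bounds $M^{-1}$. Thus $\eta\lesssim\rho\lesssim1$, and the rest follows from semialgebraicity. ∎

### 2.2. Classification of the singularities

Let $H,H'$ be basic pencils or their negatives, with parameters $\eta,\eta'$. Define
$$T_{HH'}[R]=\sum_{\alpha\ge1} MA_\alpha RA'_\alpha M'^*.$$
Replacing $H$ by $-H$ replaces $M$ by $-M^*$. Thus $T:=T_{HH}=M\mathcal S[\cdot]M^*$ and $\widehat T:=T_{H,-H}=M\mathcal S[\cdot]M$.

**Proposition 2.2 (Types).** *We have $|\det(1-T)|\asymp(\eta\rho)^a$ and $|\det(1-\widehat T)|\asymp(\eta\rho)^b$, where the only possibilities are these.*

| type | regular | non-Hermitian | bulk | edge | cusp |
|---|---|---|---|---|---|
| $\beta$ | $2$ | $1$ or $4/3$ | $1$ | $3/2$ | $4/3$ |
| $(a,b)$ | $(0,0)$ | $(1,1)$ | $(1,0)$ | $(\frac13,\frac13)$ | $(\frac12,\frac12)$ |

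*For small $\eta,\eta'$ the following also hold.*

1. *If $\pm H,\pm H'$ represent distinct non-regular classes, then $\|(1-tT_{HH'})^{-1}\|\lesssim1$ for $t\in[0,1]$.*
2. *If $\beta=1$, then $\|g-M\|\lesssim\|(1-\widehat T)[g-M]\|$.*
3. *If $1<\beta<2$, there is $\omega\in\mathbb C$ with $|\omega|\asymp\eta$ and $\omega\,\partial_zM(z)|_{z=i\eta}=V+O(\rho^2)$.*

*Proof. Step 1: The regular case.* By (2.2), $T[V]=V-\eta MM^*$. So the Perron eigenvalue of $T$ lies at distance $\asymp\eta/\rho$ below $1$. By Cauchy–Schwarz,
$$\|T_{HH'}^n\|\lesssim(1-c\eta/\rho)^{n/2}(1-c\eta'/\rho')^{n/2}. \tag{2.4}$$
If $\beta=2$, both determinants are therefore $\asymp1$. The implicit function theorem then extends $M(z)$ analytically to $z=0$, with Hermitian values for real $z$. So $H(s)$ is invertible. Conversely, invertibility gives $\beta=2$.

*Step 2: Fixed points.* Let $\beta,\beta'<2$, and put $K_\alpha=M_0A_\alpha$. By (2.2),
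$$\sum K_\alpha V_0K_\alpha^*=V_0,\qquad\sum K_\alpha^*\mathcal S[V_0]K_\alpha=\mathcal S[V_0].$$
Suppose $\sum K_\alpha RK_\alpha'^*=R$. In bases where $V_0=V_0'=1$,
$$\sum(K_\alpha R-RK'_\alpha)(K_\alpha R-RK'_\alpha)^*=\sum K_\alpha RR^*K_\alpha^*-RR^*.$$
The right side has zero trace against $\mathcal S[V_0]>0$. So the fixed points are exactly the $R=SV_0'$ with $K_\alpha S=SK'_\alpha$ for all $\alpha\geq1$. Since $M_0A_0=1+\sum K_\alpha^2$, this condition is equivalent to
$$PH'=HS,\qquad P=M_0^{-1}SM_0'. \tag{2.5}$$
We solve (2.5) by Lemma A.1. Geometric and algebraic multiplicities of the eigenvalue $1$ agree by (2.4).

For distinct classes $S=0$, which proves (1).

For a self-adjoint atom and $H'=H$, the matrix $S$ is scalar. Hence $\det(1-T)\asymp\eta/\rho$. For $H'=-H$, a nonzero solution requires $M_0=M_0^*$. So $1-\widehat T$ is boundedly invertible if $\beta=1$.

For a Hermitization, let $J=\operatorname{diag}(1,-1)$. Then $JMJ=-M^*$ and $\widehat T[RJ]=T[R]J$, so the two determinants agree. With $H'=H$, (2.5) forces $S=\operatorname{diag}(c_1,c_2)$ and $P=\operatorname{diag}(c_2,c_1)$. If $\beta=1$, the diagonal blocks of $M_0$ are nonzero, so $c_1=c_2$ and $\det(1-T)\asymp\eta$. The limiting kernel of $1-\widehat T$ is then spanned by $V_0J$. Since $\operatorname{Tr}J(g-M)=0$, (2) follows. If $\beta>1$, then $M_0$ is off-diagonal, and the fixed space is spanned by the two diagonal blocks of $V_0$.

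*Step 3: The case $1<\beta<2$.* Now $M_0=M_0^*$. We study the zeros of
$$\mathcal F(M,Z)=M^{-1}+Z-A_0+\mathcal S[M]$$
near $(M_0,0)$. We take $Z=z$ for a self-adjoint atom and $Z=\operatorname{diag}(z_1,z_2)$ for a Hermitization. The derivative $\partial_M\mathcal F=-M^{-1}(1-\widehat T)[\cdot]M^{-1}$ is symmetric for the trace form. Its kernel at $M_0$ was found in Step 2, and it pairs nondegenerately with the allowed $Z$.

The zeros therefore form an analytic manifold. As coordinates we may use $x=\operatorname{Tr}(M-M_0)$ in the first case, and twice the traces of the diagonal blocks, $x_1,x_2$, in the second. By Jacobi's identity for minors of an inverse,
$$|\det(1-\widehat T)|\asymp|\det\partial Z/\partial x|. \tag{2.6}$$

In the second case, invariance under congruence by $\operatorname{diag}(t,t^{-1})$ gives $z_1=x_2f_1(x_1x_2)$ and $z_2=x_1f_2(x_1x_2)$. The identity $\operatorname{Tr}J(\mathcal FM+M\mathcal F)=0$ reads $z_1x_1=z_2x_2$. So $f_1=f_2=f$, and $Z=z$ is scalar on the curve $x_1=x_2=x$.

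In both cases we obtain
$$M=M_0+xV_0+O(x^2),\qquad z=cx^k+O(x^{k+1}),$$
with $k\ge2$. The constant $c\ne0$ is real by conjugation symmetry. The $k$ small roots of $z(x)=i\eta$ thus have arguments bounded away from $0$ and $\pi$. Each root in the upper half plane gives a solution of (2.1) with $\operatorname{Im}M>0$. For $k\ge4$ there would be at least two such roots, contradicting uniqueness.

Hence $k\in\{2,3\}$, $\rho\asymp|x|\asymp\eta^{1/k}$, and (3) holds with $\omega=z'(x)\operatorname{Im}x$. For a self-adjoint atom, (2.6) is $\asymp\rho^{k-1}\asymp\eta/\rho$. For a Hermitization $k$ is odd, so $k=3$ and $f$ has a simple zero at $0$. Then (2.6) is $\asymp\rho^4\asymp\eta\rho$. ∎

### 2.3. Reduction to basic pencils

With the principal logarithm, put
$$\Phi(Z)=\operatorname{Tr}\log(H(X)-Z),\qquad\varphi(Z)=(\operatorname{Tr}\otimes\tau)\log(H(s)-Z),$$
and $\Psi(\eta)=\Phi(i\eta)-N\varphi(i\eta)$. The limit $\varphi(i0)$ is finite since $M$ is bounded.

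**Proposition 2.3.** *Take finitely many basic pencils of distinct classes. With probability tending to one they are invertible at $X$. The real and imaginary parts of the variables $\Psi(0)/\sqrt{\log N}$ converge jointly to independent centred Gaussians, with variances $(a+b)/2$ and $(a-b)/2$ respectively.*

*Proof of Theorems 1.1 and 1.2.* We have $\det r(X)=\pm\det\widetilde L(X)/\det L(X)$, and both determinants factor over diagonal blocks. The Fuglede–Kadison determinant obeys the same rules [HS]. For an atom, the centred log-determinant is $\operatorname{Re}\Psi(0)$, or half of it if $H$ is a Hermitization. This gives Theorem 1.1.

For a self-adjoint atom, the centred number of negative eigenvalues is $-\operatorname{Im}\Psi(0)/\pi$. Theorem 1.2 now follows from (A.1). ∎

## 3. Random characteristics

In this section $X$ consists of independent GUE matrices.

### 3.1. A local law without stability

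**Lemma 3.1.** *Let $H$ be any self-adjoint pencil, and suppose $V^{1/2}YV^{1/2}\ge\kappa\ge1/N$. For $0<w\le cN\kappa$,*
$$\mathbb P\Big(\|V^{-1/2}(g-M)V^{-1/2}\|>\frac{Cw}{N\kappa}\Big)\le Ce^{-cw^2/\log N}.$$
*The constants depend only on $m$ and $d$.*

*Proof.* After a congruence, $V=1$ and $\mathcal S[1]=\operatorname{diag}(\sigma_j)$. Then $|A_\alpha^{jk}|^2\le\min(\sigma_j,\sigma_k)$, and $\sigma_j\le1$ by (2.2).

Let $X_t$ be Hermitian Brownian motions that start at $0$ and equal $X$ at time $1$. Define $G_t=(H(X_t)-Z_t)^{-1}$ and $g_t=\langle G_t\rangle$, where
$$dZ_t=-\mathcal S[g_t]\,dt,\qquad Z_0=Z+\mathcal S[M].$$
Then $g_0=M$, and Itô's formula gives $dG_t=-G_t\,dH\,G_t$. So
$$\delta_t=g_t-M,\qquad\Xi_t=\int_0^t(1-u)\mathcal S[dg_u],\qquad\mathfrak m_t=\int_0^t\operatorname{Tr}(G_u\,dH)$$
are local martingales. With $\bar Z_t=Z+(1-t)\mathcal S[M]$, integration by parts gives
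$$Z_t-\bar Z_t=(1-t)\mathcal S[\delta_t]-\Xi_t. \tag{3.1}$$

Put $y=\operatorname{diag}(y_j)$, where $y_j=\kappa+(1-t)\sigma_j$. Stop all processes when $\|\delta_t\|$ or $\|y^{-1/2}(Z_t-\bar Z_t)y^{-1/2}\|$ reaches $1/2$. Until then $\operatorname{Im}Z_t\ge y/2$. By the Ward identity, the $N\times N$ blocks of $G_t$ satisfy
$$\|G^{jk}\|^2\lesssim\frac1{y_jy_k},\qquad\|G^{jk}\|_{HS}^2\lesssim\frac N{\max(y_j,y_k)}.$$
The quadratic variation of $g^{pq}$ has density at most $CN^{-3}\sum_{\alpha,j,k}|A_\alpha^{jk}|^2\|G^{kq}G^{pj}\|_{HS}^2$. With $\nu_t=\sum_j\sigma_j/y_j$, we get
$$d[g^{pq}]\lesssim\frac{\nu_t\,dt}{N^2y_py_q},\qquad d[\Xi]\lesssim\frac{\nu_t\,dt}{N^2},\qquad d[\mathfrak m]\lesssim\nu_t\,dt,\qquad\int_0^1\nu_t\,dt\lesssim\log N. \tag{3.2}$$
The second bound uses $(1-t)^2\sigma_p\sigma_q\le y_py_q$.

Outside an event of the stated probability, $\sup\|\delta_t\|\le w/(N\kappa)$ and $\sup\|\Xi_t\|\le w/N$. By (3.1) the flow is then never stopped, and $Z_1=Z-\Xi_1$. Now apply (2.3) to $g$. ∎

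### 3.2. The determinant along the flow

Let $H$ be basic and $Z=i\eta$. Put
$$\ell(\eta)=N\eta^\beta\asymp N\eta\rho,\qquad y_t=\eta+(1-t)\rho .$$
For the rest of this section, $(\log N)^{1/4}\le\ell\le\log N$. In the original coordinates, (3.2) gives
$$[g]_t\lesssim\frac1{(Ny_t)^2},\qquad(N\rho)^2\,d[\Xi]+d[\mathfrak m]\lesssim\frac{\rho\,dt}{y_t}. \tag{3.3}$$

**Lemma 3.2.** *Suppose $N\rho\sup_t\|\Xi_t\|=O_{\mathbb P}(w)$ with $1\le w=o(\ell)$. Then the flow is not stopped, with probability tending to one, and*
$$g(i\eta)-M=o_{\mathbb P}(\rho),\qquad\Psi(\eta)=\mathfrak m_1+O_{\mathbb P}(w^2/\ell).$$

*Proof.* The first two claims follow as in Lemma 3.1. By Itô's formula,
$$d\operatorname{Tr}\log(H(X_t)-Z_t)=d\mathfrak m_t+\tfrac N2\operatorname{Tr}g_t\mathcal S[g_t]\,dt .$$
Also $\varphi=\operatorname{Tr}\log M^{-1}+\frac12\operatorname{Tr}M\mathcal S[M]$, since both sides have differential $-\operatorname{Tr}M\,dZ$ and they agree at $i\infty$. Using $\int_0^1\mathcal S[\delta_t]\,dt=\Xi_1$, we obtain
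$$\Psi(\eta)=\mathfrak m_1+\frac N2\int_0^1\operatorname{Tr}\delta_t\mathcal S[\delta_t]\,dt-N\int_0^1\operatorname{Tr}\big(g(i\eta-u\Xi_1)-M\big)\Xi_1\,du .$$
The second term is $O_{\mathbb P}(1/\ell)$ by (3.3). By (2.3), the third is at most $CN\|\Xi_1\|(\|\delta_1\|+\rho\|\Xi_1\|/\eta)=O_{\mathbb P}(w^2/\ell)$. ∎

### 3.3. Quadratic variations

We drive the flows of all pencils by the same Brownian motions. The flow of $-H$ has resolvent $-G_t^*$ and martingale $\overline{\mathfrak m}$.

**Lemma 3.3 (Two resolvents).** *Fix $t$ such that $N\rho y_t$ and $N\rho'y_t'$ are at least $(\log N)^5$. If the flows have not been stopped, then w.o.p., for all $\|R\|\le1$,*
$$\langle G_tRG_t'^*\rangle=(1-tT_{HH'})^{-1}[MRM'^*]+O\Big((\log N)^{-2}\sqrt{\rho\rho'/(y_ty_t')}\Big).$$

*Proof.* Consider $H\oplus(-H')$, with its nonconstant coefficients multiplied by $\sqrt t$. At the point $\bar Z_t\oplus(-\bar Z_t'^*)$, the solution of (2.1) is $M\oplus(-M'^*)$. Take the ball $\varepsilon\le1/4$ around this point, in the sense of (2.3). The imaginary part of the solution stays comparable on this ball.

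Lemma 3.1 with $w=(\log N)^2$, and a polynomial net, give a local law with relative error $O((\log N)^{-3})$ uniformly on the ball, w.o.p. Differentiate in the direction $\begin{pmatrix}0&R\\0&0\end{pmatrix}$ by Cauchy's formula. At block diagonal points, the derivative of the averaged resolvent has corner $-\langle GRG'^*\rangle$. At the centre, the derivative of the solution of (2.1) has corner $-(1-tT_{HH'})^{-1}[MRM'^*]$.

By (3.1) and (3.3), the actual point $Z_t\oplus(-Z_t'^*)$ has $\varepsilon\lesssim(\log N)^{-3}$ w.o.p. A second application of Cauchy's formula absorbs this displacement. ∎

All integrands below are polynomially bounded, so we may integrate this estimate in $t$.

**Lemma 3.4.** *The variables $\mathfrak m_1/\sqrt{\log N}$ have the joint limit stated in Proposition 2.3. Lemma 3.2 applies with $w=\sqrt{\log\log N}$ if $\beta>1$. It applies with $w=\sqrt{\log N}$ whenever $\sqrt{\log N}=o(\ell)$, which we assume if $\beta=1$.*

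*Proof.* In the regular case $\int\rho\,dt/y_t\lesssim1$, and all claims follow from (3.3). Otherwise define $t_*$ by $N\rho y_{t_*}=(\log N)^5$. Then $\int_{t_*}^1\rho\,dt/y_t\lesssim\log\log N$.

*Step 1: The size of $\Xi$.* The choice $w=\sqrt{\log N}$ follows from (3.3). Let $1<\beta<2$, $t\le t_*$ and $Y_t=\operatorname{Im}Z_t$. The matrix $B=Y_t^{1/2}G_tY_t^{1/2}$ is normal, with $\operatorname{Im}B=B^*B$. Hence
$$\tfrac2N\operatorname{Tr}|B|^4=\operatorname{Tr}Y_t\operatorname{Im}g_t-\operatorname{Re}\operatorname{Tr}Y_t\langle G_tY_tG_t\rangle. \tag{3.4}$$
The map $\mathcal D=(1-t\widehat T)^{-1}[M\cdot M]$ has norm $O(\rho/y_t)$ by (2.4). Differentiating (2.1) gives
$$\mathcal D\big[1+(1-t)\mathcal S[\partial_zM]\big]=\partial_zM.$$
Multiply by $\omega$ from Proposition 2.2(3). This gives $\mathcal D[\operatorname{Im}\bar Z_t]=V+O(\rho\eta/y_t+\rho^2)$.

By Lemma 3.3, the leading terms in (3.4) therefore cancel. The right side is $O(y_t\rho\epsilon_t)$, where $\epsilon_t=\eta/y_t+\rho+(\log N)^{-2}$. Consequently
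$$d[\Xi]\lesssim\frac{(1-t)^2}{N^3}\operatorname{Tr}|G_t|^4\,dt\lesssim\frac{\epsilon_t}{(N\rho)^2}\,\frac{\rho\,dt}{y_t}.$$
Since $\rho\le N^{-c}$, we have $\int\epsilon_t\rho\,dt/y_t\lesssim1$. Adding the times after $t_*$ gives $(N\rho)^2\,\mathbb E[\Xi]_1\lesssim\log\log N$.

*Step 2: Covariances.* By Step 1, no flow is stopped, with probability tending to one. The density of the covariation $[\mathfrak m,\overline{\mathfrak m'}]$ is the trace of the linear map
$$R\mapsto\sum_\alpha\langle G_tA_\alpha RA'_\alpha G_t'^*\rangle .$$
Up to time $t_*\wedge t_*'$, Lemma 3.3 replaces this trace by
$$\operatorname{Tr}\big((1-tT_{HH'})^{-1}T_{HH'}\big)=-\partial_t\log\det(1-tT_{HH'}),$$
with total error $o(1)$. Later times contribute $O(\sqrt{\log N\log\log N})$, by Cauchy–Schwarz and (3.3).

For distinct classes the integral is $O(1)$ by Proposition 2.2(1). For $H'=\pm H$, (2.4) lets us extend it to $t=1$ at cost $O(\log\log N)$. Its imaginary part is bounded, since all eigenvalues of $T_{HH'}$ lie in the unit disc. As $\eta\rho=N^{-1+o(1)}$, we get
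$$[\mathfrak m,\overline{\mathfrak m}]_1/\log N\to a,\qquad[\mathfrak m,\mathfrak m]_1/\log N\to b$$
in probability. The martingale central limit theorem finishes the proof. ∎

## 4. Comparison with Gaussian matrices

Fix $\delta\in(0,1/10)$. For each basic pencil define $\eta_0$ by
$$\ell(\eta_0)=\ell_0:=(\log N)^{1/2+\delta}.$$
Write $G_{jk}$ for the $m\times m$ blocks of $G$, and put $\Lambda_{jk}=\|G_{jk}-\mathbf 1_{j=k}M\|/\rho$.

By the Ward identity, $\|\partial_\eta G_{jk}\|\le(\|\operatorname{Im}G_{jj}\|+\|\operatorname{Im}G_{kk}\|)/\eta$. Moreover, $\eta\operatorname{Im}G$ increases with $\eta$. Thus for $\theta\le\eta$,
$$\|G_{jk}(i\theta)-G_{jk}(i\eta)\|\lesssim\frac\eta\theta\,\rho(\eta)\big(1+\Lambda_{jj}(\eta)+\Lambda_{kk}(\eta)\big). \tag{4.1}$$
The same holds for $M$, without the $\Lambda$'s.

For each position $e=\{p,q\}$ let $\zeta_e=\sqrt N((X_\alpha)_{pq})_\alpha$. These vectors are independent. In the ensemble $X^t$, each $\zeta_e$ independently has its original law with probability $t$, and the GUE law otherwise. For bounded smooth $f$,
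$$\partial_t\mathbb Ef(X^t)=\sum_e\mathbb E\Delta_e .$$
Here $\Delta_e$ is the difference of the conditional means of $f$ after $\zeta_e$ is replaced by a fresh sample $\zeta'$ from either law. We expand around $X^t$ by Taylor's formula. Terms of order below $n_e$ cancel, where $n_e=4$ off the diagonal and $n_e=3$ on it. Note that $\sum_eN^{-n_e/2}\lesssim1$.

**Lemma 4.1 (Resolvent entries).** *All moments of $\Lambda_{jk}(\eta_0)$ are bounded, uniformly in $j,k,t$ and $N$.*

*Proof.* Fix a large $P$. For $\eta=2^n\eta_0\le1$ and $\ell=\ell(\eta)$, we prove by downward induction that
$$\mathbb P(\Lambda_{jk}(\eta)>1)\le\ell^{-P}\quad\text{for all }j,k,t. \tag{4.2}$$
Suppose this is known at all larger scales. By (4.1), $\Lambda_{jk}(\eta)\lesssim4^n$ if the corresponding $\Lambda$'s at scale $2^n\eta$ are at most $1$. The same bound is trivial if $2^n\eta>1$. Therefore
$$\mathbb P(\Lambda_{jk}(\eta)>x)\lesssim_P\ell^{-P}x^{-P/2}\qquad(x\ge C). \tag{4.3}$$
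Once the induction is complete, (4.3) proves the lemma.

Let $u=(G_{jk}-\mathbf 1_{j=k}M)/\rho$ and $f=\chi(u)^Q$, with $Q=8(P+1)$. Here $0\le\chi\le1$ is smooth, vanishes for $\|u\|\le1/2$, and equals $1$ for $\|u\|\ge1$.

For GUE, Lemma 3.1 gives $\|g-M\|\le\rho/4$ outside probability $Ce^{-c\ell^2/\log N}$. Condition on the unitary conjugacy class of $X$. Concentration of quadratic forms in Haar vectors bounds every $L^p$ norm of $G_{jk}-\mathbf 1_{j=k}g$ by $C_p\|G\|_{HS}/N\lesssim\rho\ell^{-1/2}$. Hence $\mathbb Ef(X^0)\lesssim\ell^{-P-1}$.

Let $D=1+|\zeta_e|+\max\Lambda_{pq}$, the maximum taken over $p,q\in e\cup\{j,k\}$. If $D>N^{1/10}$, use $|\Delta_e|\le N^{-2}D^{20}$. The event $|\zeta'|>N^{1/10}$ is negligible. In the remaining case the resolvent expansion in $\zeta_e$ converges. Derivatives of $G_{jk}$ are products of blocks of $G$. Up to factors $(D+|\zeta'|)^C$ with absolute $C$, we have the following bounds along the Taylor segment, and $u$ moves by $O(N^{-1/2}/\rho)=O(\ell^{-1/2})$.

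* If $e\cap\{j,k\}=\emptyset$, the derivatives of $u$ of orders one to four are bounded by $\Gamma_e=\rho^{-1}\sum_{p\in e}(\|G_{jp}\|^2+\|G_{pk}\|^2)\lesssim D^2$. Put $w_e=N^{-n_e/2}\Gamma_e$.
* If $e$ meets $\{j,k\}$ but is not contained in it, first derivatives contain an off-diagonal block and are $O(1)$. Higher ones are $O(1/\rho)$. Put $w_e=(N\rho)^{-2}$.
* If $e\subset\{j,k\}$, all derivatives are $O(1/\rho)$. Put $w_e=(N\rho^2)^{-n_e/2}$.

Thus $|\Delta_e|\lesssim w_eD^C$. For a small absolute $c>0$ and $D\le\ell^c$, we even have
$$|\Delta_e|\lesssim w_e\ell^{1/4}(\chi(u)+\ell^{-1/4})^{Q-4}.$$
The Ward identity and $N\rho^2\gtrsim\ell$ give $\sum_ew_e\lesssim(1+\Lambda_{jj}+\Lambda_{kk})/\ell$.

Each $w_e$ is also at most $D^2$ times a deterministic weight, and these weights have bounded sum. By (4.3) and (H2), the events $D>\ell^c$ therefore contribute $O(\ell^{-P-1})$ when $P$ is large. Altogether,
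$$|\partial_t\mathbb Ef|\lesssim\ell^{-1/2}\,\mathbb E(\chi+\ell^{-1/4})^{Q-4}+\ell^{-P-1}\lesssim\mathbb Ef+\ell^{-P-1}.$$
Gronwall's inequality gives (4.2) for large $N$. ∎

Define
$$\eta_1=\begin{cases}(\log N)^{-1/10}\eta_0,&\beta=1,\\ N^{-\epsilon}\eta_0,&\beta>1,\end{cases}$$
where $\epsilon>0$ is so small that $N^\epsilon\rho(\eta_0)\le1$.

**Lemma 4.2 (Comparison).** *Let $f$ be a fixed smooth function, bounded together with its derivatives, of finitely many variables $\Psi(\eta_0)/\sqrt{\log N}$ and $\Psi(\eta_1)/\sqrt{\log N}$. Then $\mathbb Ef(X^1)-\mathbb Ef(X^0)\to0$. The same holds with $\log N$ in place of $\sqrt{\log N}$.*

*Proof.* A derivative of order $n$ of $\Phi$ in the entries at position $e$ is $O(\max_{p,q\in e}\|G_{pq}\|^n)$. By (4.1) and Lemma 4.1, these blocks are $O((\log N)^{1/10})$ in every $L^p$. The Taylor expansion above gives $|\partial_t\mathbb Ef|\lesssim(\log N)^{4/10-1/2}$. ∎

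## 5. The smallest eigenvalues

Let $\mu_j$ be the eigenvalues of $H(X)$, and let $\mu_*=\min|\mu_j|$. For $\theta\le\eta$ put
$$k(\theta)=\sum_j\frac{\theta^2}{\mu_j^2+\theta^2},\qquad K_\eta(\theta)=\sum_j\frac{\eta^2}{\mu_j^2+\eta^2}\,\frac\theta{\theta+|\mu_j|}.$$
We have $\Psi'(t)=-iN\operatorname{Tr}(g-M)(it)$. For $t\le\eta$,
$$N\|g(it)-g(i\eta)\|\lesssim\frac{K_\eta(t)}t+\frac{k(\eta)}\eta,\qquad\|M(it)-M(i\eta)\|\lesssim\rho(\eta)\log\frac\eta t .$$
Integrating, and using $k(\eta)=N\eta\operatorname{Tr}\operatorname{Im}g(i\eta)$, we get
$$|\Psi(\theta)-\Psi(0)|\lesssim K_\eta(\theta)\log\Big(2+\frac\theta{\mu_*}\Big)+N\theta\big(\rho(\eta)+\|(g-M)(i\eta)\|\big)\log\frac{2\eta}\theta. \tag{5.1}$$

**Lemma 5.1 (Hole-filling).** *Suppose that $X$ is Gaussian or that $\beta=1$. There is $c_0\in(0,1/2]$, depending only on $H$, such that for each fixed $C$,*
$$\mathbb EK_{\eta_0}(\theta)^2\lesssim\ell_0^2(\theta/\eta_0)^{c_0},\qquad(\log N)^{-C}\eta_0\le\theta\le\eta_0 .$$
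*In particular, for some $C$ we have $\mu_*\ge(\log N)^{-C}\eta_0$ with probability tending to one.*

*Proof.* Write $\eta=\eta_0$, $\ell=\ell_0$ and $K=K_\eta$. Unless indicated otherwise, $G,g,M,\rho$ are evaluated at $i\eta$. By Lemma 4.1, $g-M=O(\rho)$ and $\|G\|_{HS}^2=k(\eta)/\eta^2=O(\ell/\eta^2)$ in every $L^p$.

*Step 1: An overlap bound.* With $B=A_0-2\mathcal S[\operatorname{Re}M]$, we claim that
$$\mathbb E\|GBG\|_{HS}^2\lesssim\ell\rho^2/\eta^4. \tag{5.2}$$
This is trivial if $\beta=1$. For Gaussian $X$, let $\mathcal L=N^{-1}\Delta-X\cdot\nabla$ be the Ornstein–Uhlenbeck generator. Then $\mathcal LG=2G\mathcal S[g]G+G(H-A_0)G$, so
$$GBG=-\mathcal LG+G+i\eta G^2+2G\mathcal S[g-\operatorname{Re}M]G.$$
The last three terms satisfy (5.2), because $\eta\lesssim\rho$. For the first we use the identity $\mathbb E|\mathcal Lf|^2=N^{-1}\mathbb E|\nabla f|^2+N^{-2}\mathbb E|\nabla^2f|^2$. It gives
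$$\mathbb E\|\mathcal LG\|_{HS}^2\lesssim N^{-1}\mathbb E\|G\|_{HS}^4+N^{-2}\mathbb E\|G\|_{HS}^6\lesssim\ell\rho^2/\eta^4 .$$

*Step 2: The loop equation.* Gaussian integration by parts gives
$$\mathbb E\operatorname{Tr}\big[(A_0-i\theta)g(i\theta)-g(i\theta)\mathcal S[g(i\theta)]\big]=m .$$
For general entries and $\beta=1$, the cumulant expansion adds an error $O(N^{-1/2}(\log N)^{C'})$, by (4.1) and Lemma 4.1. This error is negligible below.

Write $g(i\theta)=R_\theta+iI_\theta$ with Hermitian $R_\theta,I_\theta$. The real part of the equation says that
$$\mathbb E\operatorname{Tr}\big[I_\theta\mathcal S[I_\theta]+\theta I_\theta+BR_\theta-(R_\theta-\operatorname{Re}M)\mathcal S[R_\theta-\operatorname{Re}M]\big]$$
does not depend on $\theta$. By Lemma 2.1, $\operatorname{Tr}I_\theta\mathcal S[I_\theta]\gtrsim k(\theta)^2/(N\theta)^2$ w.o.p. Comparing $\theta$ with $\eta$ gives
$$\frac{\mathbb Ek(\theta)^2}{(N\theta)^2}\lesssim\mathbb E\|R_\theta-R_\eta\|^2+\rho^2+\mathbb E|\operatorname{Tr}B(R_\theta-R_\eta)|. \tag{5.3}$$

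Now $\operatorname{Re}G(i\theta)-\operatorname{Re}G=|G|\,\frac{(\eta^2-\theta^2)H}{H^2+\theta^2}\,|G|$. The middle factor has Hilbert–Schmidt norm at most $\eta^2\sqrt{k(\eta)}/\theta$. By (5.2), the last term of (5.3) is $O(\ell\rho/(N\theta))$. The same formula shows that
$$N\theta\|R_\theta-R_\eta\|\le A(\theta):=\sum_j\frac{\eta^2}{\mu_j^2+\eta^2}\,\frac{\theta|\mu_j|}{\mu_j^2+\theta^2}.$$
Hence $\mathbb Ek(\theta)^2\lesssim\mathbb EA(\theta)^2+\ell^2\theta/\eta$.

*Step 3: Integration.* Term by term, $K\le k+A$, $A\le2K$ and $A\le2\theta K'$. So $\psi=\mathbb EK^2$ satisfies
$$\psi\le C_1\theta\psi'+C_2\ell^2\theta/\eta,\qquad\psi(\eta)\lesssim\ell^2,$$
where $C_1\ge2$ depends only on $H$. Integrating $(\theta^{-c_0}\psi)'$ with $c_0=1/C_1$ proves the bound. The last claim follows because $\mu_*\le\theta$ implies $K(\theta)\ge1/4$. ∎

## 6. Completion of the proofs

### 6.1. Proof of Proposition 2.3

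Choose $\delta<c_0/20$ for all the given pencils.

*Step 1: Removing the regularization.* We show that for both Gaussian and general entries,
$$\Psi(\eta_1)-\Psi(0)=o_{\mathbb P}(\sqrt{\log N}). \tag{6.1}$$
For $\beta=1$, (5.1) and Lemma 5.1 bound the left side by $O_{\mathbb P}(\ell_0(\log N)^{-c_0/20}\log\log N)$.

Let $\beta>1$, and consider
$$\operatorname{Re}(\Phi(i\eta_0)-\Phi(i\eta_1))=\frac12\sum_j\log\frac{\mu_j^2+\eta_0^2}{\mu_j^2+\eta_1^2}.$$
For Gaussian entries this is $O_{\mathbb P}(\ell_0\log\log N)$ by Lemma 5.1. Its deterministic counterpart is $O(\ell_0)$. By Lemma 4.2 it is therefore $o_{\mathbb P}(\log N)$ for general entries. All terms are nonnegative, so $\mu_*\ge N^{-\epsilon/2}\eta_0$ with probability tending to one. Then $K_{\eta_0}(\eta_1)\le N^{-\epsilon/2}k(\eta_0)$, and (5.1) gives (6.1).

This also proves invertibility. By (6.1) and Lemma 4.2, it remains to treat Gaussian entries.

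*Step 2: Gaussian entries, $\beta>1$.* Run the flow with $\ell(\eta)=(\log N)^{1/4}$. Lemmas 3.2 and 3.4 give $\Psi(\eta)=\mathfrak m_1+o_{\mathbb P}(1)$ and $k(\eta)=O_{\mathbb P}(\ell)$. By (5.1) with $\theta=\eta$ and Lemma 5.1,
$$\Psi(0)=\mathfrak m_1+O_{\mathbb P}(\ell\log\log N).$$

*Step 3: Gaussian entries, $\beta=1$.* Run the flow at $\eta_0$. It gives $\Psi(\eta_0)=\mathfrak m_1+o_{\mathbb P}(\sqrt{\log N})$. For $\theta\in[\eta_1,\eta_0]$, evaluate everything at $i\theta$ and put $\mathcal E=1+(i\theta-A_0+\mathcal S[g])g$. By (2.1),
$$(1-\widehat T)[g-M]=M\mathcal S[g-M](g-M)-M\mathcal E.$$
By Proposition 2.2(2), there is $c_1>0$ such that $\|g-M\|\le c_1$ implies $\|g-M\|\lesssim\|\mathcal E\|$.

The entries of $\mathcal E=\langle(H-A_0)G\rangle+\mathcal S[g]g$ are Gaussian divergences $X\cdot u-N^{-1}\operatorname{div}u$, with $u$ linear in $G/N$. Therefore
$$\mathbb E\|\mathcal E\|^2\lesssim N^{-3}\mathbb E\|G\|_{HS}^2+N^{-4}\mathbb E\|G\|_{HS}^4\lesssim\frac{\ell_0^2}{(N\theta)^4}\lesssim(\log N)^{-3/5}.$$
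Take a geometric grid in $[\eta_1,\eta_0]$ whose ratio is a constant close to $1$. It has $O(\log\log N)$ points, so $\mathcal E=o_{\mathbb P}(1)$ simultaneously on the grid. Start from $\eta_0$ and use (2.3) between grid points. This gives $\|g-M\|\le c_1$ on the whole interval, with probability tending to one. Thus
$$|\Psi(\eta_0)-\Psi(\eta_1)|\lesssim N\int_{\eta_1}^{\eta_0}\|\mathcal E\|\,d\theta=O_{\mathbb P}(\ell_0(\log N)^{-3/10}).$$

With (6.1), we have $\Psi(0)=\mathfrak m_1+o_{\mathbb P}(\sqrt{\log N})$ in all cases. Lemma 3.4 completes the proof. ∎

### 6.2. Proof of Corollary 1.3

Let $y_1,y_2$ be the variables corresponding to $W_1,W_2$. They are non-Hermitian atoms of distinct classes. At $s$, the operator $y_1y_1^*+y_2y_2^*$ is bounded below, so $q$ has a bounded inverse. Its linearization therefore has only regular atoms. Both $y_1$ and $y_2$ have multiplicity $2$ in $\mathsf T\mathsf T^*$, which gives the variance $2\cdot2^2\cdot\frac14=2$.

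For the counting function put
$$\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad B_1=\begin{pmatrix}4\gamma^2&i\gamma\\-i\gamma&0\end{pmatrix},\quad B_2=\begin{pmatrix}0&i\gamma\\-i\gamma&1/\lambda\end{pmatrix},\quad H_\lambda=\begin{pmatrix}(E-x_1)\sigma&y_1&y_2\\y_1^*&-B_1^{-1}&0\\y_2^*&0&-B_2^{-1}\end{pmatrix}.$$
Eliminating the constant blocks leaves $\begin{pmatrix}4\gamma^2W_1W_1^*&q\\q^*&W_2W_2^*/\lambda\end{pmatrix}$. The Schur complement of its positive corner is congruent to $\mathsf T^*\mathsf T-\lambda$. So $H_\lambda(X)$ has $2N+\#\{\lambda_j<\lambda\}$ negative eigenvalues. It suffices to show that $H_\lambda$ is an atom of bulk type.

Let $U\subset\mathbb C^2\oplus\mathbb C^2\oplus\mathbb C^2$ have projections $U_0,U_1,U_2$, and projection $U_{12}$ onto the last two summands. Its images under the coefficients span
$$(\sigma U_0+U_1+U_2)\oplus\big((U_0\oplus U_0)+(B_1^{-1}\oplus B_2^{-1})U_{12}\big).$$
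This space has dimension at least $\dim U_0+\dim U_{12}\ge\dim U$. Equality forces $U=U_0\oplus\sigma U_0\oplus\sigma U_0$, with $U_0$ invariant under $\sigma B_1$ and $\sigma B_2$. The eigenvectors of $\sigma B_1$ are $(0,1)$ and $(1,2i\gamma)$. Those of $\sigma B_2$ are $(1,0)$ and $(1,2i\gamma\lambda)$. None is shared for $0<\lambda<1$, so $H_\lambda$ is an atom.

Finally, $\|H_{\lambda+\eta}(s)-H_\lambda(s)\|\lesssim\eta$, so $F(\lambda+\eta)-F(\lambda)\lesssim\eta\rho(\eta)$. Hence $F'(\lambda)>0$ forces $\beta=1$. ∎

## Appendix A. Factorization of pencils

For a subspace $U$ write $U^\sharp=\sum_{\alpha\ge0}A_\alpha U$. A full pencil satisfies $\dim U^\sharp\ge\dim U$, and we call $U$ *balanced* if equality holds. Intersections of balanced subspaces are balanced, by submodularity. A maximal chain of balanced subspaces gives the triangular form of Section 1.1. Taking orthogonal complements shows that the adjoint of an atom is an atom.

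**Lemma A.1 (Schur's lemma).** *Let $L,L'$ be atoms with $PL=L'S$. Then $P=S=0$, or both are invertible. If $L=L'$, then $P=S$ is scalar. An atom equivalent to its adjoint is equivalent to a self-adjoint atom, which is unique up to congruence and sign.*

*Proof.* We have $(\ker S)^\sharp\subset\ker P$ and $(\operatorname{ran}S)^\sharp\subset\operatorname{ran}P$. The second inclusion gives $\operatorname{rank}P\ge\operatorname{rank}S$. If $S\ne0$, the first then forces $S$ to be injective, and the second forces $S$ and $P$ to be onto. If $S=0$, then $P=0$. For $L=L'$, subtract an eigenvalue of $S$ from both matrices.

If $L^*=PLQ$, then $L=Q^*PLQP^*$. So $Q=cP^{*-1}$ with $|c|=1$, and a scalar multiple of $PL$ is self-adjoint. If $H$ and $PHQ$ are both self-adjoint, the same argument gives $Q=cP^*$ with $c$ real. ∎

We next define $m_{\mathfrak a}$ by the usual Witt reduction. Let $H$ be a full self-adjoint pencil, and let $U$ be a minimal nonzero balanced subspace. Then $U'=(U^\sharp)^\perp$ is balanced, so $U\cap U'$ is $0$ or $U$.

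In the first case $H$ is congruent to a direct sum over $U\oplus U'$, whose first summand is an atom or a constant. In the second case $H$ is congruent to
$$\begin{pmatrix}0&0&L^*\\0&H'&*\\L&*&*\end{pmatrix},$$
which has the same signature as $H'$ wherever it is invertible. By iteration, $H$ reduces to a direct sum of self-adjoint atoms and constants.

Write a self-adjoint $h\ne0$ as $u^*H^{-1}u$, with $H$ full and self-adjoint. Apply the reduction to $H\oplus\begin{pmatrix}0&u^*\\u&-H\end{pmatrix}$, whose signature is that of $h$. Let $m_{\mathfrak a}(h)$ be the number of summands congruent to the basic pencil $H_{\mathfrak a}$, minus the number congruent to $-H_{\mathfrak a}$. Whenever all pencils involved are invertible,
$$\operatorname{sig}h(X)=cN+\sum_{\mathfrak a}m_{\mathfrak a}(h)\operatorname{sig}H_{\mathfrak a}(X) \tag{A.1}$$
for a fixed integer $c$. The normalized identity holds at $s$, by Sylvester's law of inertia for affiliated operators.

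## Appendix B. A lower bound for atoms

**Lemma B.1.** *For an atom $L$ of size $n$ there is $c>0$ such that $L^*L+ee^*\otimes1\ge c$ for all unit vectors $e\in\mathbb C^n$. This holds at $s$, and w.o.p. at $X$.*

*Proof.* First let $X$ be Gaussian. We have $\|L(X)\|\le C$ w.o.p. We show by induction on $k<n$ that, w.o.p., $\|L(X)v\|\ge c_k$ for all unit vectors
$$v=\sum_{j\le k}u_j\otimes f_j,$$
with orthogonal $u_j\in\mathbb C^n$ and orthonormal $f_j\in\mathbb C^N$.

If some $u_j$ is very small, this follows from the case $k-1$. By compactness and Lipschitz continuity, it remains to treat one fixed linearly independent tuple $(u_j)$, uniformly in $(f_j)$. Let $U$ be its span and $U_1=\sum_{\alpha\ge1}A_\alpha U$.

If $A_0U\not\subset U_1$, projecting onto $U_1^\perp\otimes\mathbb C^N$ gives a deterministic lower bound. Otherwise $\dim U_1\ge k+1$. For fixed $(f_j)$, project $L(X)v$ onto $\mathbb C^n\otimes\{f_j\}^\perp$. The result consists of $N-k$ independent complex Gaussian vectors, each with a fixed covariance of rank at least $k+1$, divided by $N$. Hence
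$$\mathbb P(\|L(X)v\|\le C\varepsilon)\le(C'\varepsilon)^{2(k+1)(N-k)}.$$
An $\varepsilon$-net of frames has at most $(C/\varepsilon)^{2kN}$ elements. A union bound with small fixed $\varepsilon$ completes the induction.

The case $k=n-1$ covers $e^\perp\otimes\mathbb C^N$. So $\|v\|\lesssim\|L(X)v\|+\|(e^*\otimes1)v\|$ for all $v$, which is the claim for GUE. Convergence in distribution gives it at $s$.

For general entries we use the following consequence of [AEKN, Theorem 4.7]: if a self-adjoint pencil has a bounded inverse at $s$, then its inverse at $X$ is $O(1)$ w.o.p. Let $\mathcal C$ be the column $(L;e^*)$. Apply this result to $\begin{pmatrix}z&\mathcal C^*\\\mathcal C&1\end{pmatrix}$ on finite grids of $z\in[0,c/2]$ and of $e$. It follows that $\mathcal C(X)^*\mathcal C(X)$ has no eigenvalue in $[0,c/2]$. ∎
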